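# Fukaya categories detect the J-homomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ward recently found a Weinstein 8-manifold whose wrapped Floer algebra has no lift to the sphere spectrum. That algebra is 2-torsion. We show that every element in the image of the complex $J$-homomorphism is the exact obstruction to lifting the wrapped Fukaya category of some Weinstein manifold. This gives examples at every prime $p$, in dimension $4p$. We also show that a connective commutative ring spectrum to which all Fukaya categories lift must be complex orientable. The obstructions are Morita invariant and are carried by finitely many Lagrangian spheres, so they also apply to compact Fukaya categories.

## 1. Introduction

Throughout, $R$ is a connective $E_\infty$-ring spectrum and $k=\pi_0R$. A *lift* to $R$ of a small, stable, idempotent-complete $k$-linear category $\mathcal C$ is an $R$-linear category $\widetilde{\mathcal C}$ of the same kind with $\widetilde{\mathcal C}\otimes_Rk\simeq\mathcal C$. A lift need not come from geometry, and no particular object of $\mathcal C$ is required to lift.

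For a Weinstein manifold $X$, let $\mathcal W(X;k)$ be the category of perfect modules over its wrapped Fukaya category, with coefficients in $k$. The manifolds we construct are 2-connected, so they have a unique grading and background class. Put
$$\theta_R:\ U\to U/O\simeq B(\mathbb Z\times BO)\xrightarrow{BJ}B\mathrm{Pic}(\mathbb S)\to B\mathrm{Pic}(R).$$
As in [NS, AGLW], *$R$-Maslov data* on $X$ is a nullhomotopy of $B\theta_R\circ TX:X\to B^2\mathrm{Pic}(R)$. This is the input expected for a geometric construction of Fukaya categories over $R$.

### Previous results

Álvarez-Gavela, Large and Ward [AGLW] found obstructions to Maslov data at every odd prime. These obstruct constructions, but do not rule out abstract lifts. Blakey and Porcelli [BP] showed that the $MU$-valued symplectic cohomology of $T^*\mathbb{CP}^n$, for odd $n\ge3$, is not induced from $\mathbb S$.

To our knowledge, the only previous non-lifting theorem for an integral Fukaya category is Ward's [W, Thm. 1.1]. It gives a Weinstein 8-manifold homotopy equivalent to $S^4$, with a generating Lagrangian plane $L$ such that $CW^*(L,L)$ is not the base change of an $E_1$-ring spectrum. The proof uses the obstruction to a multiplication on the mod 2 Moore spectrum. The category in this example vanishes when 2 is inverted. It therefore gives no information at odd primes, and it contains no closed exact Lagrangian brane.

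### New results

**Theorem 1.** *Let $d\ge4$, let $Z\subset S^d$ be a closed simply connected hypersurface, and let $g:Z\to U$ be any map. There is a Weinstein $2d$-manifold*
$$X\simeq\Sigma Z\vee S^d\vee\dots\vee S^d,$$
*whose stable tangent bundle has clutching function $g$ on $\Sigma Z$ and is trivial on the other summands, and there is a finite collection of Lagrangian spheres in $X$, with the following property.*

*For every $R$, if some thick subcategory of $\mathcal W(X;k)$ containing these spheres lifts to $R$, then $\theta_R\circ g$ is nullhomotopic. That is, $X$ admits $R$-Maslov data.*

So if $\theta_R\circ g$ is essential, neither the wrapped nor the compact Fukaya category lifts. Nor does the endomorphism algebra of any generator of $\mathcal W(X;k)$, or of the direct sum of the spheres, lift to an $E_1$-$R$-algebra $A$, because $\mathrm{Perf}(A)$ would be a lift of a thick subcategory containing the spheres.

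When $Z$ is a sphere, we solve the lifting problem for every $R$.

**Theorem 2.** *Let $n\ge2$, and let $\alpha$ lie in the image of the complex $J$-homomorphism $\pi_{2n-2}BU\to\pi_{2n-3}\mathbb S$. There is a $(2n-1)$-connected Weinstein $4n$-manifold $X_\alpha$ such that, for every $R$,*
$$\mathcal W(X_\alpha;k)\text{ lifts to }R\iff\alpha\text{ maps to }0\text{ in }\pi_{2n-3}R.$$
*If $\alpha$ does not map to $0$, the compact Fukaya category does not lift either.*

**Corollary 3.**

1. *For every prime $p$, there is a Weinstein $4p$-manifold whose wrapped category lifts to $\mathbb S[1/p]$, but whose wrapped and compact categories do not lift to $\mathbb S$, $\mathbb S_{(p)}$ or $\mathbb S^\wedge_p$.*
2. *For every finite set $T$ of primes and every $r$, there is an $r$-connected Weinstein manifold whose wrapped category lifts to $MU$ and to $\tau_{\le r}\mathbb S$, and lifts to $\mathbb S_{(p)}$ exactly when $p\notin T$.*

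The dimension $4p$ is the smallest in which a Weinstein manifold with $c_1=0$ can fail to have $\mathbb S_{(p)}$-Maslov data. Indeed, $BSU$ is 3-connected, and the 3-connected cover of $B^2\mathrm{Pic}(\mathbb S_{(p)})$ is $(2p-1)$-connected.

Floer theory of graded Liouville manifolds is expected always to lift to $MU$ (see [BP]). The last theorem shows that a complex orientation is necessary, whatever construction is used.

**Theorem 4.** *There are 2-connected Weinstein manifolds $X_1,X_2,\dots$ with the following property. If the wrapped or the compact Fukaya category of every $X_n$ lifts to $R$, then $R$ is complex orientable.*

Our manifolds have large middle homology, unlike Ward's. We do not treat the particular divisor complements in [AGLW, Question 1.7].

**Idea of the proof.** We arrange Lagrangian spheres so that their Floer complexes encode the face poset of a triangulation of $S^d$, together with one constructible sheaf $\mathcal F$. The microsupport of $\mathcal F$ contains a copy of $Z$ with prescribed Gauss map. The poset is rigid in the relevant range of degrees, so a lift of the category produces a lift of $\mathcal F$ to a sheaf of modules over a truncation of $R$. A theorem of Jin then constrains the Gauss map.

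## 2. Results used

### Wrapped Floer theory

We use two basic properties of partially wrapped Fukaya categories [GPS1, §2; GPS2, §5].

**(W1)** The group $HW^*(L,L')$ is the colimit of $HF^*$ over positive wrappings of $L$, or equally over negative wrappings of $L'$, in the complement of the stop. A wrapping whose boundary eventually lies in every neighbourhood of the stop is cofinal. Continuation maps are isomorphisms as long as the two boundaries stay disjoint.

**(W2)** Let $L_a$ be branes indexed by a finite poset, in general position, and disjoint at infinity from each other and from the stop. Let $\mathcal O$ be the directed $A_\infty$-category with $\mathcal O(a,b)=CF^*(L_a,L_b)$ for $a<b$, with $\mathcal O(a,a)=\mathbb Z$, and with no other morphisms. There is a functor from $\mathcal O$ to the wrapped category which induces the natural maps $HF^*\to HW^*$.

### Sheaves and cotangent bundles

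Let $M$ be a closed real analytic manifold. For $\Lambda\subset S^*M$, write $\mathrm{Sh}_\Lambda(M)$ for the derived category of sheaves of abelian groups whose microsupport at infinity lies in $\Lambda$. It is closed under colimits. The following statements are [GPS2, Thm. 1.1] and steps of its proof in §§2, 4 and 5 there.

**(S1)** Every closed subanalytic isotropic $\Lambda\subset S^*M$ is contained in the union $N$ of the conormals of some subanalytic Whitney triangulation. Let $P$ be the poset of simplices, with $s\le t$ when $s$ is a face of $t$, and let $\mathrm{st}(s)$ be the open star of $s$. Taking sections over stars gives
$$\mathrm{Sh}_N(M)\simeq\mathrm{Fun}(P,\mathrm{Mod}_{\mathbb Z}).$$
An object of this category lies in $\mathrm{Sh}_\Lambda(M)$ if and only if its microstalks vanish at the smooth Legendrian points of $N\setminus\Lambda$.

**(S2)** There is an equivalence
$$\Phi:\mathcal W(T^*M,N)^{op}\simeq\mathrm{Sh}_N(M)^c,$$
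where $c$ denotes compact objects. It takes the linking disc $D_p$ at a smooth Legendrian point $p\in N$ to a corepresentative of the microstalk at $p$.

**(S3)** Each $\mathrm{st}(s)$ is exhausted by an expanding isotopy of compact contractible smooth domains $V_s^u$, for $u\in[0,\infty)$. Their smoothed conormal Lagrangians $L_s^u$ are copies of $V_s^u$ with a cylindrical end. They form a positive isotopy in the complement of $N$, whose boundary approaches $N$. Moreover $\Phi(L_s^u)\simeq\mathbb Z_{\mathrm{st}(s)}$.

### Microsheaves over ring spectra

For a smooth Legendrian $\Lambda\subset S^*M$, microsheaves of $R$-modules form a locally constant sheaf of $R$-linear categories $\mu\mathrm{sh}^R_\Lambda$ on $\Lambda$, with stalk $\mathrm{Mod}_R$ [JT]. There is a microlocalization functor
$$m_R:\mathrm{Sh}_\Lambda(M;R)\to\Gamma(\Lambda,\mu\mathrm{sh}^R_\Lambda),$$
whose stalks are the microstalk functors. We need the following theorem of Jin [J2, Thm. 1.1], which builds on [J1].

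**(J)** The sheaf $\mu\mathrm{sh}^R_\Lambda$ is classified by the composite of the stable Gauss map $\Lambda\to U/O$ with $BJ:U/O\to B\mathrm{Pic}(R)$.

Jin states this for exact Lagrangians. The Legendrian form is the case of the cone over $\Lambda$. Sign conventions will not matter, since we only ask whether this map is null.

## 3. Lifting objects

In this section $R$ is $n$-truncated, and $\mathcal D$ is a presentable stable $R$-linear category. For a commutative $R$-algebra $A$, write $\mathcal D_A$ for the category of $A$-modules in $\mathcal D$.

**Lemma 5.** *Every $y\in\mathcal D$ has a natural finite filtration with quotients*
$$\pi_jR[j]\otimes_k(k\otimes_Ry),\qquad 0\le j\le n.$$
*Consequently:*

1. *The functor $k\otimes_R-$ is conservative.*
2. *If $k\otimes_Ry$ is compact in $\mathcal D_k$, then $y$ is compact.*
3. *If $y$ is an $R$-module and $k\otimes_Ry$ is $a$-connective, then so is $y$. If $k\otimes_Ry\simeq k[a]$, then $y\simeq R[a]$.*

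*Proof.* Tensor the Postnikov filtration of $R$ with $y$. This gives the filtration and (1).

For (2), filter the target $z$. Then $\hom(y,z)$ has a finite filtration with quotients $\hom_{\mathcal D_k}(k\otimes_Ry,\ \pi_jR[j]\otimes_Rz)$. Each of these preserves colimits in $z$.

For (3), the filtration shows that $y$ is $a$-connective and that $\pi_ay=\pi_a(k\otimes_Ry)$. If $k\otimes_Ry\simeq k[a]$, a generator of this group gives a map $R[a]\to y$. It is an equivalence by (1). ∎

The next lemma is a form of standard obstruction theory (compare [SAG, §16.2]). We prove it because we make no boundedness assumption on a lifted category.

**Lemma 6.** *Let $x\in\mathcal D_k$. Assume:*

- *$\mathrm{Ext}^{j+2}_{\mathcal D_k}(x,\ \pi_jR\otimes_kx)=0$ for $1\le j\le n$.*
- *There is a jointly conservative family of colimit-preserving $R$-linear functors $h:\mathcal D\to\mathrm{Mod}_R$ such that each $h(x)$ is bounded below.*

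*Then $x\simeq k\otimes_R\tilde x$ for some $\tilde x\in\mathcal D$.*

*Proof.* We climb the Postnikov tower. Put $A=\tau_{\le j-1}R$, $A'=\tau_{\le j}R$, $I=\pi_jR$ and $C=k\oplus I[j+1]$. Since $A'\to A$ is a square-zero extension [HA, Cor. 7.4.1.28], we have
$$A'=A\times_Ck,$$
where $k\to C$ is the zero section. Suppose that $y\in\mathcal D_A$ lifts $x$.

Tensor the sequence $I[j+1]\to C\to k$ with $y$ over $A$, and restrict along the zero section. This gives a cofibre sequence in $\mathcal D_k$:
$$I[j+1]\otimes_kx\to C\otimes_Ay\to x.$$
It splits by the first hypothesis. A splitting gives a $C$-linear map $C\otimes_kx\to C\otimes_Ay$. This map becomes an equivalence after applying $k\otimes_C-$, so it is an equivalence by Lemma 5 for the ring $C$. We obtain an object $\xi=(y,x)$ of $\mathcal D_A\times_{\mathcal D_C}\mathcal D_k$.

The base change functor $F:\mathcal D_{A'}\to\mathcal D_A\times_{\mathcal D_C}\mathcal D_k$ has right adjoint
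$$G(y,x)=y\times_{C\otimes_kx}x.$$
The unit of this adjunction is an equivalence, because $A'=A\times_Ck$. Hence $G$ kills the cofibre $(z_1,z_0)$ of the counit $FG\xi\to\xi$. In other words, $z_1\oplus z_0\to C\otimes_kz_0$ is an equivalence. So in $\mathcal D$ we have
$$z_1\simeq I[j+1]\otimes_kz_0,\qquad\text{where } z_0\simeq k\otimes_Az_1.\tag{1}$$

Each $h$ commutes with finite limits and base change. By Lemma 5, $h(y)$ is bounded below, and therefore so is $h(z_1)$. By (1), if $h(z_1)$ is $a$-connective, then it is $(a+j+1)$-connective. Thus $h(z_1)=0$ for all $h$, and $z_1=0$. This says that $G\xi\in\mathcal D_{A'}$ lifts $y$. ∎

## 4. Construction of the manifold

Fix $Z$ and $g$ as in Theorem 1. Let $M$ be the round sphere $S^d$. Let $\lambda$ be the contact form on $S^*M$, and let $\phi_t$ be its Reeb flow, which is analytic.

### 4.1. A Lagrangian with prescribed Gauss map

As a hypersurface in $S^d$, the manifold $Z$ is stably framed. A Legendrian immersion $Z\to J^1\mathbb R^{d-1}$ trivializes $TZ\otimes\mathbb C$. Comparing this trivialization with the framing gives its *rotation class* $Z\to U$. The stable Gauss map is the composite $Z\to U\to U/O$.

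Since $U/U(d-1)$ is $(2d-2)$-connected, every stable trivialization of $TZ\otimes\mathbb C$ comes from an unstable one. By Gromov's $h$-principle [CE, Ch. 7], there is therefore a Legendrian immersion with rotation class $g$. A generic one is an embedding. Regard it as a Legendrian
$$Z\subset J^1\mathbb R^{d-1}\subset S^*\mathbb R^d\subset S^*M,$$
and perturb it to be real analytic [CE, Cor. 6.25].

We now use the U-shaped doubling construction (compare [Gu, GPS1, NS]). For small $\epsilon>0$, the map $(z,t)\mapsto\phi_t(z)$ embeds $Z\times[0,\epsilon]$. Choose an embedded U-shaped curve $c\subset(0,\infty)_r\times[0,\epsilon]_t$ whose two ends run to $r=\infty$ along $t=0$ and $t=\epsilon$. Put
$$K_\delta=\{\,r\,\phi_{t+\delta}(z):(r,t)\in c,\ z\in Z\,\}\subset T^*M.$$
The Liouville form restricts to $r\,dt$, which is pulled back from $c\cong\mathbb R$. So $K_\delta\cong Z\times\mathbb R$ is an embedded exact Lagrangian with cylindrical ends. It is simply connected and stably parallelizable, so it has a brane structure, unique up to shift. Let
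$$\Lambda=\partial_\infty K_0=Z\sqcup\phi_\epsilon(Z),$$
and choose $N\supset\Lambda$ and $P$ as in (S1).

**Lemma 7.** *There is $\delta_0>0$ such that $\phi_\delta(\Lambda)\cap N=\emptyset$ for $0<\delta\le\delta_0$.*

*Proof.* The set $\{(z,t)\in\Lambda\times[0,1]:\phi_t(z)\in N\}$ is compact and subanalytic. It has finitely many components, each connected by piecewise $C^1$ subanalytic paths. Since $\Lambda$ and $N$ are isotropic, along such a path we have
$$0=\lambda\big(\tfrac{d}{du}\phi_{t(u)}z(u)\big)=t'(u).$$
So $t$ takes only finitely many values on this set. ∎

Thus $K=K_{\delta_0}$ is an object of $\mathcal W(T^*M,N)$. By (S2), there is a sheaf $\mathcal F\in\mathrm{Sh}_N(M)$ with
$$\hom(\Phi(L),\mathcal F)\simeq CW^*(L,K)^\vee,\tag{2}$$
naturally in $L$. Here $\vee$ denotes the derived $\mathbb Z$-linear dual.

**Lemma 8.** *The sheaf $\mathcal F$ lies in $\mathrm{Sh}_\Lambda(M)$. Its microstalk at a generic point of $Z$ is a shift of $\mathbb Z$.*

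*Proof.* As $\delta$ decreases to $0$, the boundary of $K_\delta$ approaches $N$. So the $K_\delta$ form a cofinal negative wrapping of $K$. By (W1),
$$HW^*(D_p,K)=HF^*(D_p,K_0)$$
for every smooth Legendrian point $p$ of $N$.

The disc $D_p$ can be placed near infinity, in an arbitrarily small cone around $p$. It meets the cone over $N$ transversely in one point. It is therefore disjoint from $K_0$ if $p\notin\Lambda$, and meets $K_0$ transversely once if $p\in\Lambda$. The lemma follows from (2), (S1) and (S2). ∎

### 4.2. A directed category

Let $P^+=P\cup\{\infty\}$, with $\infty$ the greatest element, and put $L_\infty=K$. Choose $L_s=L_s^{u(s)}$ for $s\in P$ one at a time, going downwards in a linear extension of the order. At each step, take $u(s)$ so large that for all $u\ge u(s)$ the boundary of $L_s^u$ misses the boundaries already chosen. This is possible by (S3), since those boundaries form a compact set disjoint from $N$. Then put the Lagrangians in general position by compactly supported Hamiltonian perturbations.

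By (W1), the map $HF^*(L_a,L_b)\to HW^*(L_a,L_b)$ is an isomorphism whenever $a<b$ in $P^+$. For $s,t\in P$, statements (S1)–(S3) give
$$CW^*(L_s,L_t)\simeq\hom(\mathbb Z_{\mathrm{st}(t)},\mathbb Z_{\mathrm{st}(s)})\simeq\begin{cases}\mathbb Z&s\le t,\\0&\text{otherwise.}\end{cases}$$

Let $\mathcal O$ be the directed category of the $L_a$. We have shown that $\mathcal O\to\mathcal W(T^*M,N)$ is fully faithful on the objects indexed by $P$. The diagram $s\mapsto\mathbb Z_{\mathrm{st}(s)}$ therefore comes from a functor of $\infty$-categories $e:P\to\mathcal O$ with $e_s=L_s$. For $s<t$, the arrow $e_s\to e_t$ generates $H^*\mathcal O(e_s,e_t)=\mathbb Z$. By (2),
$$\mathcal O(e_s,K)^\vee\simeq\mathcal F(\mathrm{st}(s))\quad\text{as functors of }s\in P.\tag{3}$$

### 4.3. Closing the Lagrangians to spheres

Take a disc bundle $D\subset T^*M$ so large that the $L_a$ are cylindrical and pairwise disjoint near $\partial D$ and outside $D$. Each $L_a\cap D$ is diffeomorphic to a compact connected domain $V_a\subset S^d$. For $s\in P$, the domain $V_s$ is contractible. The domain $V_\infty$ is a tubular neighbourhood of the original hypersurface $Z$. Let $W_a$ be the closure of $S^d\setminus V_a$.

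Glue $T^*W_a$ to $D$ along the Legendrian $L_a\cap\partial D\cong\partial W_a$, as in [EGL, §2]. Explicitly, choose a handle decomposition of $W_a$ relative to its boundary, with no 0-handles. For each handle, attach a Weinstein handle of the same index, with the complexified framing, and extend the Lagrangian across it. Use disjoint attaching regions for different $a$.

Let $X$ be the completion of the result. It contains the Lagrangian spheres
$$S_a=(L_a\cap D)\cup W_a\cong S^d,\qquad a\in P^+.$$
Outside $D$ they are pairwise disjoint, and the Liouville form vanishes on them.

Up to homotopy, $X$ is the homotopy pushout of
$$D\longleftarrow\coprod_aV_a\longrightarrow\coprod_aS_a.$$
Each $V_a$ has homotopy dimension less than $d$, so its maps to $D\simeq S^d$ and to $S_a$ are null. Hence
$$X\simeq S^d\vee\bigvee_a(S^d\vee\Sigma V_a)\simeq\Sigma Z\vee S^d\vee\dots\vee S^d.$$

The stable framing of $S^d$ stably trivializes $TX$ over $D$ and over each $S_a$. The two trivializations differ on $V_a$ by a map $V_a\to U$. For $a\in P$ this map is null, and for $a=\infty$ it is the rotation class $g$. So $TX$ is as stated in Theorem 1. In particular, $X$ has $R$-Maslov data if and only if $\theta_R\circ g$ is null.

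Both $X$ and $D$ are 2-connected, so the grading and background class of $X$ restrict to those of $T^*M$. Each $L_a$ is simply connected, so its brane structure extends to $S_a$.

**Proposition 9.** *Put $f=S_\infty$. There is a functor $e:P\to\mathcal W(X;\mathbb Z)$ with $e_s=S_s$, such that:*

1. *For $s<t$, the group $\mathrm{Ext}^*(e_s,e_t)$ is $\mathbb Z$, generated by the arrow $e_s\to e_t$.*
2. *The functor $s\mapsto\hom(e_s,f)^\vee$ corresponds to $\mathcal F$ under (S1).*
3. *For each $a$, we have $\mathrm{Ext}^*(S_a,S_a)=H^*(S^d)$, and $\hom(c,S_a)$ is a perfect complex for every $c\in\mathcal W(X;\mathbb Z)$.*

*Proof.* Use almost complex structures on $X$ and $T^*M$ which agree on $D$ and are of contact type near $\partial D$. By the integrated maximum principle [AS, Lemma 7.2], all polygons defining the directed categories of the $L_a$ and of the $S_a$ lie in $D$. So the directed category of the $S_a$ is also $\mathcal O$.

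By (W2), we get a functor $\mathcal O\to\mathcal W(X;\mathbb Z)$. It is a quasi-isomorphism on $\mathcal O(a,b)$ for $a<b$, because closed Lagrangians need no wrapping. Compose it with the functor $e$ of §4.2. Then statement 1 follows from §4.2, and statement 2 follows from equation (3). Statement 3 holds for any exact Lagrangian sphere. ∎

## 5. Proof of Theorem 1

Let $\mathcal C\subset\mathcal W(X;k)$ be a thick subcategory containing the $S_a$, and let $\widetilde{\mathcal C}$ be a lift to $R$. We keep the names $e$ and $f$ after base change to $k$.

**Step 1: we may assume that $R$ is $(d-3)$-truncated.** Put $R'=\tau_{\le d-3}R$. Then $\widetilde{\mathcal C}\otimes_RR'$ is a lift to $R'$. Since $Z$ is simply connected, $\theta_R\circ g$ lifts to the universal cover $B^2GL_1(R)$ of $B\mathrm{Pic}(R)$. The fibre of $B^2GL_1(R)\to B^2GL_1(R')$ is $(d-1)$-connected, and $\dim Z=d-1$. So $\theta_R\circ g$ is null if $\theta_{R'}\circ g$ is. We replace $R$ by $R'$.

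**Step 2: the object $f$ lifts.** Let $\mathcal D=\mathrm{Ind}(\widetilde{\mathcal C})$, so that $\mathcal D_k=\mathrm{Ind}(\mathcal C)$. The functors $h_c=\hom(c,-)$, for $c\in\widetilde{\mathcal C}$, are $R$-linear, preserve colimits and are jointly conservative. By Proposition 9(3),
$$h_c(S_a)=\hom_{\mathcal C}(k\otimes_Rc,S_a)$$
is bounded below. For any discrete $k$-module $I$, we have
$$\mathrm{Ext}^i(f,I\otimes_kf)=H^i(S^d;I)=0\qquad\text{for }3\le i\le d-1.$$
Lemma 6 gives a lift $\tilde f\in\mathcal D$.

**Step 3: the whole diagram $e$ lifts.** Regard $e$ as a single object of $\mathrm{Fun}(P,\mathcal D)_k=\mathrm{Fun}(P,\mathcal D_k)$. The end formula for natural transformations gives a spectral sequence with finitely many columns:
$$E_1^{q,r}=\prod_{s_0<\dots<s_q}\mathrm{Ext}^r(e_{s_0},I\otimes_ke_{s_q})\ \Longrightarrow\ \mathrm{Ext}^{q+r}(e,I\otimes_ke).$$

By Proposition 9(1) and (3), the row $r=0$ is the simplicial cochain complex of the nerve of $P$, with coefficients in $I$. (This is the mechanism of Gerstenhaber and Schack [GS].) The only other nonzero term is $E_1^{0,d}$. The nerve of $P$ is a triangulation of $S^d$, so
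$$\mathrm{Ext}^i(e,I\otimes_ke)=H^i(S^d;I)=0\qquad\text{for }0<i<d.$$
Apply Lemma 6 in $\mathrm{Fun}(P,\mathcal D)$, using the functors $h_c\circ\mathrm{ev}_s$. We obtain a lift $\tilde e:P\to\mathcal D$.

**Step 4: the sheaf $\mathcal F$ lifts.** By Lemma 5(2), each $\tilde e_s$ is compact. Hence
$$k\otimes_R\hom(\tilde e_s,\tilde f)\simeq\hom_{\mathcal C}(e_s,f).$$
The right side is perfect over $k$. So $\hom(\tilde e_s,\tilde f)$ is perfect over $R$, again by Lemma 5(2), and its $R$-linear dual commutes with base change. Define
$$\mathcal G:P\to\mathrm{Mod}_R,\qquad\mathcal G(s)=\hom_R\big(\hom(\tilde e_s,\tilde f),R\big).$$
Pull back along the stratification map $M\to P$ to regard $\mathcal G$ as a constructible sheaf of $R$-modules on $M$. By Proposition 9(2),
$$k\otimes_R\mathcal G\simeq k\otimes_{\mathbb Z}\mathcal F.$$

**Step 5: microlocalization.** By Lemma 5, $\mathcal G$ has a finite filtration with quotients $\pi_jR[j]\otimes_{\mathbb Z}\mathcal F$. These lie in $\mathrm{Sh}_\Lambda(M)$, by Lemma 8 and closure under colimits. Microsupport depends only on the underlying sheaf of spectra, so $\mathcal G\in\mathrm{Sh}_\Lambda(M;R)$.

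Let $p$ be a generic point of $Z$, lying over $x\in M$. For a suitable analytic test function $\varphi$, the microstalk at $p$ is
$$\mu_p\mathcal G=\mathrm{fib}\Big(\mathcal G_x\to\operatorname*{colim}_{B}\ \Gamma(B\cap\{\varphi<0\};\mathcal G)\Big),$$
where $B$ runs over small balls around $x$. Sections over a subanalytic open set are a finite limit of stalks, as one sees by refining the triangulation. So $\mu_p$ commutes with base change. By Lemma 8, $k\otimes_R\mu_p\mathcal G$ is a shift of $k$. By Lemma 5(3), $\mu_p\mathcal G$ is a shift of $R$.

Thus $m_R(\mathcal G)|_Z$ is a global section of $\mu\mathrm{sh}_Z^R$ which is invertible at $p$. Since $Z$ is connected, it is invertible everywhere. Tensoring with this section trivializes $\mu\mathrm{sh}_Z^R$. By (J), the classifying map of this sheaf of categories is $\theta_R\circ g$, which is therefore null. ∎

## 6. Proofs of the remaining results

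**Lemma 10.** *Let $E$ be a complex vector bundle over a connected finite based complex $Q$. There is a map $g_E:\Sigma Q\to U$ such that $\theta_R\circ g_E$ is adjoint to*
$$Q\xrightarrow{E-\operatorname{rk}E}BO\xrightarrow{J}\mathrm{Pic}(R).$$
*In particular, $\theta_R\circ g_E$ is null if and only if $E$ is $R$-orientable.*

*Proof.* Embed the underlying real bundle of $E$ in $Q\times\mathbb R^l$, so that its complex structure $j$ is orthogonal. The Bott map sends $E_q$ to the loop of Lagrangian subspaces $e^{\pi it}E_q\oplus E_q^\perp$, for $0\le t\le1$.

Let $u_t(q)\in U(l)$ act by $e^{\pi it}e^{\pi tj}$ on $E_q\otimes_{\mathbb R}\mathbb C$, and by the identity on its orthogonal complement. Then $u_0=u_1=1$, and $u_t(q)\mathbb R^l$ is the Bott loop. Set $g_E(q,t)=u_t(q_0)^{-1}u_t(q)$, where $q_0$ is the base point. ∎

### Proof of Theorem 4

Let $E=\mathcal O(1)$ over $\mathbb{CP}^n$. Embed the $(2n+1)$-dimensional polyhedron $Y=\Sigma\mathbb{CP}^n$ in $S^{4n+4}$, and let $Z$ be the boundary of a smooth regular neighbourhood. By general position, the retraction $\rho:Z\to Y$ is $(2n+2)$-connected. So $Z$ is simply connected, and $\rho$ has a section up to homotopy. Let $X_n$ be the manifold of Theorem 1 for $g=g_E\circ\rho$.

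Suppose that the wrapped or compact category of $X_n$ lifts to $R$. Then $\theta_R\circ g_E\circ\rho$ is null, and hence so is $\theta_R\circ g_E$. By Lemma 10, $E$ has a Thom class. This is a class in $\widetilde R^2(\mathbb{CP}^{n+1})$ which restricts to a generator on $\mathbb{CP}^1$. Its powers restrict to a basis of $R^*(\mathbb{CP}^n)$, so the map $R^*(\mathbb{CP}^{n+1})\to R^*(\mathbb{CP}^n)$ is onto.

If this holds for all $n$, the class $1\in\widetilde R^2(\mathbb{CP}^1)$ extends compatibly over every $\mathbb{CP}^n$. By the Milnor sequence it extends over $\mathbb{CP}^\infty$. Such an extension is a complex orientation. ∎

### Proof of Theorem 2

Put $d=2n$, and choose a complex bundle $E$ over $S^{d-2}$ with $J(E)=\alpha$. Let $Z=S^{d-1}$ be the equator, let $g=g_E$, and let $X_\alpha$ be the manifold of §4. It is homotopy equivalent to a wedge of $d$-spheres. By Lemma 10, the class
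$$[\theta_R\circ g]\in\pi_{d-1}B\mathrm{Pic}(R)=\pi_{d-3}R$$
is the image of $\alpha$. So Theorem 1 gives both non-lifting statements.

Now suppose that $\alpha$ maps to zero. We construct a lift.

*The caps are contractible.* The cap $W_\infty$ is a union of two discs. For $s\in P$, the subcomplex $M\setminus\mathrm{st}(s)$ is a deformation retract of the complement of the barycentre of $s$, so it is contractible. By (S3), the closures of the sets $M\setminus V_s^u$ form a neighbourhood basis of this subcomplex, and the inclusions between them are homotopy equivalences. A sufficiently small member of this basis includes into $W_s$ through a contractible neighbourhood. That inclusion is both null and a homotopy equivalence, so $W_s$ is contractible.

Let $\Lambda'=\coprod_a\partial_\infty L_a$, with components $\Lambda_i$. Each $\Lambda_i$ bounds a contractible cap, so $H_1(\Lambda_i)=0$. After a small isotopy, we may assume that $\Lambda'$ and its ribbon $D^*\Lambda'\subset S^*M$ are analytic.

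*A pushout presentation.* We use two further results. First, the wrapped category of a union of two Weinstein sectors along a Weinstein hypersurface is the pushout of their wrapped categories [GPS1, Thm. 1.28]. Second, the functor $\mathcal W(T^*\Lambda')^{op}\to\mathcal W(T^*M,\Lambda')^{op}$ is identified with the left adjoint $m^L$ of microlocalization, and cotangent fibres of $\Lambda'$ correspond to corepresentatives of microstalks [GPS2, Thm. 1.4 and the commutative square following it].

The cotangent bundle of a contractible cap has wrapped category $\mathrm{Perf}(k)$, generated by a cotangent fibre [GPS2, §6]. So $\mathcal W(X_\alpha;k)^{op}$ is the pushout of
$$\mathrm{Sh}_{\Lambda'}(M;k)^c\ \xleftarrow{\ m_k^L\ }\ \bigoplus_i\Gamma(\Lambda_i,\mu\mathrm{sh}^k_{\Lambda_i})^c\ \xrightarrow{\ \oplus\kappa_i\ }\ \bigoplus_i\mathrm{Perf}(k).\tag{4}$$
The functor $\kappa_i$ takes cotangent fibres to cotangent fibres. It therefore sends the corepresentative of the microstalk at a base point $p_i\in\Lambda_i$ to a shift of $k$.

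*The left arrow lifts.* The category $\mathrm{Sh}_{\Lambda'}(M;R)$ is compactly generated, and $m_R$ preserves limits and colimits [JT, NS]. So its left adjoint $m_R^L$ preserves compact objects. Microsupport and microstalks are computed on underlying sheaves of spectra. Hence $m_k$ is obtained from $m_R$ by passing to $k$-modules, and $m_R^L$ lifts $m_k^L$.

*The right arrow lifts.* For $s\in P$, the Gauss map of $\partial_\infty L_s$ extends over the contractible manifold $L_s$, so it is null. Both components of $\partial_\infty K$ are Legendrian isotopic to $Z$, and $\theta_R\circ g$ is null by assumption. By (J), every $\mu\mathrm{sh}^R_{\Lambda_i}$ is therefore trivial. Choose trivializations under which the stalk at $p_i$ is the microstalk. They identify the source of $m_R^L$ with local systems of $R$-modules on $\Lambda'$, and likewise over $k$ by base change.

A $k$-linear functor $\mathrm{Loc}(\Lambda_i;k)^c\to\mathrm{Perf}(k)$ has the form $C_*(\Lambda_i;-\otimes\mathcal L)$ for a local system $\mathcal L$. For $\kappa_i$, the stalk of $\mathcal L$ is a shift of $k$. Since $H_1(\Lambda_i)=0$, this local system is constant. So $\kappa_i$ is a shift of $C_*(\Lambda_i;-)$, and the same formula defines a lift over $R$.

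The whole diagram (4) thus lifts to $R$. Base change preserves pushouts, so the opposite of the lifted pushout is a lift of $\mathcal W(X_\alpha;k)$. ∎

### Proof of Corollary 3

We use Adams' results on the image of $J$ [Ad]. The complex $J$-homomorphism hits $\eta\in\pi_1\mathbb S$. The image of the real $J$-homomorphism in $\pi_{4m-1}\mathbb S$ is cyclic. Its order is divisible by 24 and by every prime $p$ with $(p-1)\mid2m$. The complex image has index at most 2 in the real image.

For (1), apply Theorem 2 with $n=p$ and with $\alpha\in\pi_{2p-3}\mathbb S$ of order $p$.

For (2), take $m>r$ divisible by $p-1$ for every $p\in T$. Apply Theorem 2 with $n=2m+1$ and with $\alpha\in\pi_{4m-1}\mathbb S$ of order $\prod_{p\in T}p$. This class vanishes in $MU$ and in $\tau_{\le r}\mathbb S$. It vanishes in $\mathbb S_{(p)}$ exactly when $p\notin T$. ∎
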